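\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{remark*}{Remark}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bK}{\mathbb K}
\newcommand{\bL}{\mathbb L}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ga}{\mathbb G_a}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\Sc}{\mathcal S}
\newcommand{\der}{\mathrm{der}}
\newcommand{\ep}{\varepsilon}
\newcommand{\hH}{\widehat H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ind}{ind}
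\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\oH}{H}

\begin{document}

\title[Finite multiplicities for spherical pairs]{Finite multiplicities for spherical pairs over local fields of arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the finite multiplicity conjecture of \cite{AAG}. Let $G$ be a reductive group over a non-Archimedean local field $F$, and let $H$ be an algebraic subgroup such that $H(F)$ has finitely many orbits on the flag variety of $G(F)$. Then every irreducible smooth representation of $G(F)$ has a finite dimensional space of $H(F)$-invariant functionals. The characteristic of $F$ is arbitrary, and there is no tameness, separability or wavefront assumption.

We also show that the orbit condition is equivalent to finite generation of the Hecke modules $\Sc(G(F)/H(F))^K$, and that it forces relative matrix coefficients of cuspidal representations to have compact support modulo the center.
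\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

Harmonic analysis on a homogeneous space begins with the question whether irreducible representations occur in it with finite multiplicity. Let $F$ be a non-Archimedean local field, $G$ a connected reductive group over $F$, $P$ a minimal parabolic subgroup, and $H<G$ any algebraic subgroup. Following \cite{AAG}, the pair $(G,H)$ is called \emph{$F$-spherical} if $P(F)\backslash G(F)/H(F)$ is finite. Aizenbud, Avni and Gourevitch state in \cite[\S 2.3]{AAG} the conjecture that all such pairs, in all characteristics, have finite multiplicities.

The real analog is known \cite{KO,KS}. Over non-Archimedean fields the conjecture was proved by Delorme \cite{Del} for symmetric pairs in characteristic different from 2, and by Sakellaridis and Venkatesh \cite{SV} for wavefront spherical varieties of split groups in characteristic 0. In these cases, the stabilizer of a point that goes to infinity tends to a group containing the unipotent radical of a proper parabolic subgroup. This is false for general spherical pairs. In positive characteristic there are further obstacles: there is no exponential map, the local structure theorem fails in its usual form, and orbit maps may be inseparable.

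In this paper we prove the conjecture in full.

\begin{introtheorem}[see Theorem \ref{thm:mult}]\label{A}
Let $(G,H)$ be an $F$-spherical pair. Then for any smooth representation $\pi$ of $G(F)$ of finite length,
$$\dim\Hom_{H(F)}(\pi,\bC)<\infty .$$
The same holds for all the groups $\Ext^i_{H(F)}(\pi,\bC)$.
\end{introtheorem}

In \cite[Theorem A]{AAG}, finite generation of Hecke modules is proved for $F$-spherical pairs under the assumption of finite multiplicities. We obtain an unconditional criterion.

\begin{introtheorem}[see Theorem \ref{thm:fg}]\label{B}
The pair $(G,H)$ is $F$-spherical if and only if, for every compact open subgroup $K<G(F)$, the space $\Sc(G(F)/H(F))^K$ is finitely generated over the Hecke algebra $\cH_K(G(F))$.
\end{introtheorem}

Both theorems follow from a version of the next one, applied to the Levi subgroups of $G$.

\begin{introtheorem}[see Theorem \ref{thm:supp}]\label{C}
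Let $(G,H)$ be an $F$-spherical pair, $V$ a cuspidal representation of $G(F)$ and $\xi\in V$. Then there is a compact set $\Omega\subset G(F)/H(F)$ such that, for every $H(F)$-invariant functional $\lambda$ on $V$, the function $g\mapsto\lambda(g^{-1}\xi)$ is supported in $Z(G)(F)\Omega$.
\end{introtheorem}

\begin{remark*}
Two examples in characteristic 2 show how the rational condition differs from the geometric one. The diagonal torus of $\mathrm{SL}_2$ is spherical, but not $F$-spherical, since $F^\times/F^{\times2}$ is infinite. On the other hand, let $D$ be the quaternion division algebra, and embed $H=\mathrm{PGL}_1(D)$ in $\mathrm{PGL}_2\times H$ as the graph of the Frobenius morphism. Then $H(F)$ is transitive on the flag variety $\mathbb P^1(F)$, although all the orbit maps have zero differential. Our theorems include pairs of this kind.
\end{remark*}

The proof has a local part and a global part. In the local part we study the limit of the stabilizers of a sequence of points that goes to infinity modulo the center. We find inside it a subgroup $H'$ of algebraic nature, such that $G/H'$ carries an extra automorphism $T$. On an open set, $T$ moves the orbits of a unipotent radical in the same way as a central element of the corresponding Levi subgroup.

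In the global part we prove that such a space has no cuspidal spectrum. Suppose that it has. We spread it out over a global field and form a non-zero theta series which is cuspidal at one place. At a second place we use a test function that comes from the open set above, so that its translates by the powers of $T$ satisfy a linear recursion over the Bernstein center. The corresponding theta series are pushed into the cusps, and hence their inner products with a cusp form decay faster than any exponential. This contradicts the recursion. The argument uses no information on the construction or the characters of cuspidal representations, which is why it works in all characteristics.

\begin{remark*}
The globalization of distinguished cuspidal representations by Poincar\'e series is taken from \cite{PS,GL}. Vanishing of cuspidal periods was studied for particular pairs in \cite{AGR}. The reduction to cuspidal components uses a criterion of Bernstein as in \cite{AAG}; see also \cite[\S 3.6]{BP}. Proposition \ref{prop:polar} is a form of the polar decomposition, which appears in \cite{BO} for symmetric pairs in characteristic different from 2, and in \cite{KK} in characteristic 0.
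\end{remark*}

\subsection{Structure of the paper}$ $

In Section \ref{sec:prel} we fix notation and introduce the tools that handle inseparability.

In Section \ref{sec:deg} we construct the limit subgroup. Subsections \ref{ss:eigen} and \ref{ss:polar} give a polar decomposition. In Subsection \ref{ss:unip} we produce unipotent elements in the limit, and in Subsection \ref{ss:smooth} we assemble them into an algebraic group.

In Section \ref{sec:van} we prove the vanishing theorem. This section is independent of Section \ref{sec:deg}.

In Section \ref{sec:main} we deduce Theorems \ref{A}, \ref{B} and \ref{C}.

\section{Preliminaries and notation}\label{sec:prel}

We fix a uniformizer $\varpi$ of $F$ and denote by $p$ the characteristic exponent of $F$. An algebraic group is an affine group scheme of finite type. Subgroups, characters and cocharacters are defined over the ground field. For a cocharacter $\lambda$ of a group $S$, or an action of $\Gm$ on $S$, we use the subgroups $P_S(\lambda)=Z_S(\lambda)\ltimes U_S(\lambda)$ of \cite[\S2.1]{CGP}. Thus $U_S(\lambda)$ is contracted by $\lambda(c)$ as $c\to0$. We denote by $S^\natural$ the largest smooth subgroup of $S$. It has the same points as $S$ over all separable extensions \cite[Lemma C.4.1]{CGP}.

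Representations of $G(F)$ are smooth and complex. We call one cuspidal if all its proper Jacquet modules vanish. We denote by $G^1<G(F)$ the common kernel of the absolute values of the characters of $G$, and by $\Sc(X)$ the space of locally constant compactly supported functions on $X$.

We will use the following standard facts.
\begin{enumerate}
\item[(F1)] If $S$ acts on a variety $Y$, then the $S(F)$-orbits in $Y(F)$ are locally closed, and the orbit maps are open onto the orbits \cite[\S\S 1, 6]{BZ}. In particular, the image of $S(F)$ under a homomorphism is closed. If $S$ is unipotent and $Y$ is affine, then the orbits are closed \cite[Theorem 1.2]{GGM}.
\item[(F2)] If $Y$ is smooth and irreducible, then any non-empty open subset of $Y(F)$ is Zariski dense.
\item[(F3)] A smooth connected unipotent group has a largest split subgroup, and the quotient by it is wound. A wound group is a successive extension of commutative wound groups, and any torus acts on it trivially \cite[Appendix B]{CGP}. Its group of $F$-points is compact \cite[Chapter VI]{Oes}.
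\end{enumerate}

\subsection{Weil restriction along the Frobenius}\label{ss:weil}$ $

Suppose that $p>1$. A \emph{$\varpi$-field} is an extension $E$ of $\bF_p(\varpi)$ such that $1,\varpi,\dots,\varpi^{p-1}$ is a basis of $E$ over $E^p$. Examples are $F$, its separable closure $F_s$, the finite separable extensions of $\bF_p(\varpi)$, and their completions. Any extension of $\varpi$-fields is separable.

For an affine scheme $Y$ of finite type over a $\varpi$-field, let $Y^{[d]}$ be its Weil restriction along the $d$-th power of the Frobenius. Explicitly, one substitutes $\sum_{0\le j<p^d}\varpi^jx_j^{p^d}$ for each coordinate $x$. The tower $\cdots\to Y^{[1]}\to Y$ is the one that defines Kato's relative perfection \cite{Kat}. Its maps are bijective on points over $\varpi$-fields, and are homeomorphisms on local and adelic points. We identify these sets of points. The functor $Y\mapsto Y^{[d]}$ preserves products, closed embeddings, smoothness, and geometric connectedness of smooth schemes.

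Let $S$ be a smooth connected group. The map $S^{[d]}\to S$ is onto, and the geometric points of its kernel are unipotent. Hence every character of $S^{[d]}$ has a power that comes from $S$. The inclusion $\Gm\subset\Gm^{[d]}$ lifts $p^d\lambda$ to $S^{[d]}$, for every cocharacter $\lambda$ of $S$. We replace cocharacters by such multiples without further mention. In this way a representation of $G^{[d]}$ decomposes into weight spaces for a split torus $A<G$, with weights in $X^*(A)_\bQ$, and the $p^d$-th powers in $A(E)$ act on the weight spaces by scalars.

If $F$ has characteristic 0, then ``$\varpi$-field'' means any field of characteristic 0, and $Y^{[d]}=Y$.

\begin{lem}\label{lem:section}
Let $\alpha:Y\to G$ be a morphism from an $F$-variety to a smooth connected group.
\begin{enumerate}
\item[(i)] Suppose that $\alpha(Y(F))$ has non-empty interior. Then for some $d$ there is an \'etale morphism $\Sigma\to G^{[d]}$, with $\Sigma(F)\neq\emptyset$, such that $\Sigma\to G$ factors through $\alpha$.
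\item[(ii)] Suppose that $Y$ is a smooth connected group and $\alpha$ is a homomorphism. Let $Y_d$ be the image of $Y^{[d]}$ in $Y\times G^{[d]}$. Then $Y_d(F)=Y(F)$, and for large $d$ the kernel of $Y_d\to G^{[d]}$ is a smooth subgroup of $\ker\alpha$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $k\subset F$ be a countable dense $\varpi$-field over which $\alpha$ is defined. By Baire's theorem, some $g\in\alpha(Y(F))$ is a generic point of $G^{[d]}$ over $k$ for all $d$. Let $E_d\subset F$ be generated over $k$ by the coordinates of $g$ in $G^{[d]}$. Then $E=\bigcup E_d$ is a $\varpi$-field, so $F/E$ is separable.

Choose $y\in Y(F)$ over $g$. By separability, the Zariski closure of $y$ over $E$ is \'etale over an affine space near $y$. Since $E$ is dense in $F$, we can move $y$ in this closure to a point that is separable algebraic over $E$, and hence over some $E_d$. Let $\Sigma$ be the base change to $F$ of a small enough $k$-variety with function field $E_d(y)$.

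(ii) We have $Y^{[d]}\to Y_d\subset Y\times_GG^{[d]}$, which gives the equality of points and the inclusion of kernels. Let $I_d$ be the image of $Y^{[d]}$ in $G^{[d]}$. Both $E=\bigcup F(I_d)$ and $\bigcup F(Y^{[d]})$ are $\varpi$-fields, so the compositum $E\cdot F(Y)$ is separably generated over $E$. Hence $F(Y_d)=F(I_d)\cdot F(Y)$ is separably generated over $F(I_d)$ for large $d$. Thus the homomorphism $Y_d\to I_d$ is smooth.
\end{proof}

\subsection{Two valued fields}$ $

We will take limits using the following two extensions of $F$.
\begin{itemize}
\item The ultrapower $\bK$ of $F$ with respect to a fixed non-principal ultrafilter on $\mathbb N$. Its valuation ring consists of the classes of bounded sequences, and the reduction map is the limit along the ultrafilter.
\item The field of Puiseux series $\bL=\bigcup_mF((t^{1/m}))$, with the valuation $\ord_t$.
\end{itemize}
Let $E$ be either of them. It is a $\varpi$-field with divisible value group. Its valuation ring $\cO$ is henselian, contains $F$ and has residue field $F$. We write the valuation multiplicatively as $|\cdot|$. Note that it is \emph{trivial on $F$}. For a vector space $V$ over $F$, we denote by $\|\cdot\|$ the maximum norm on $V(E)$ in any $F$-basis.

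Since $\cO=\bigoplus_{j<p}\varpi^j\cO^p$, we have $Y^{[d]}(\cO)=Y(\cO)$, compatibly with the reduction $y\mapsto\bar y$. We call the elements of $G(\cO)$ \emph{integral}, and those with $\bar g=1$ \emph{infinitesimal}.

\subsection{Degenerate subgroups}$ $

Let $Q=LN=P_G(\kappa)$ be a parabolic subgroup of a reductive group $G$, where $L=Z_G(\kappa)$.

\begin{defn}
An algebraic representation $V$ of $G^{[d]}$ is \textbf{$Q$-regular} if its lowest $\kappa$-weight space is a line, and the weight $\chi\in X^*(L)_\bQ$ of this line satisfies $\langle\chi,\alpha^\vee\rangle<0$ for all absolute roots $\alpha$ of $N$. We denote by $\ell$ the coordinate along this line. It is an $N$-invariant functional. A non-zero vector $y\in V(E)$ is \textbf{good} if $|\ell(y)|=\|y\|$.
\end{defn}

\begin{lem}\label{lem:proper}
Let $V$ be $Q$-regular, $y\in V(E)$ and $n\in N(E)$. If $y$ and $ny$ are good, then $n$ is integral. In particular, $N(F)$ acts properly on $\{y\in V(F)\mid\ell(y)\ne0\}$.
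\end{lem}

\begin{proof}
Let $y_0$ be the vector of the lowest line with $\ell(y_0)=1$. We may assume that $\ell(y)=1$, so that $y$ and $ny$ are integral. Suppose that $n$ is not integral. Since the value group is divisible, there is $s$ with $|s|<1$ such that $n'=\kappa(s)n\kappa(s)^{-1}$ is integral and $\bar n'\neq1$. After rescaling, both $\kappa(s)y$ and $\kappa(s)ny$ reduce to $y_0$. Hence $\bar n'y_0=y_0$.

Write the Bruhat decomposition $\bar n'=u_1wu_2$ in $G(F_s)$, with respect to a Borel subgroup of the opposite parabolic $Q^-$. The unipotent elements $u_i$ fix $y_0$. So $w$ fixes $\chi$, and therefore lies in $L$. Thus $\bar n'\in Q^-\cap N=1$, a contradiction. The last assertion is the case $E=\bK$.
\end{proof}

The proof applies equally over any non-Archimedean local $\varpi$-field in place of $F$. The next definition connects the two parts of the paper.

\begin{defn}\label{def:deg}
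Let $G$ be semisimple and let $\mu$ be a central cocharacter of $L$. A smooth connected subgroup $H'<G^{[d]}$ is \textbf{$(Q,\mu)$-degenerate} if it has no non-trivial characters, is normalized by $\mu$, and satisfies the following conditions.
\begin{enumerate}
\item[(D1)] The set $N(F)\,Z_G(\mu)(F)\,H'(F)$ has non-empty interior in $G(F)$.
\item[(D2)] $H'$ fixes a vector $y$ with $\ell(y)\ne0$ in a $Q$-regular representation.
\item[(D3)] $H'$ fixes a non-zero vector $y'$, in some representation of $G^{[d]}$, on which $\mu$ acts by a non-trivial character.
\end{enumerate}
\end{defn}

\section{Limits of Spherical Subgroups}\label{sec:deg}

The goal of this section is to find a degenerate subgroup in every limit of stabilizers. For the application to Jacquet modules we have to allow projections of algebraic groups to Levi subgroups. In positive characteristic, the projection of a group of points can be much smaller than the group of points of the projection. We therefore work in the following setting.

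\medskip
\noindent$(*)$ \emph{$G\ltimes N'$ is a parabolic subgroup of a reductive group, with Levi subgroup $G$. The group $H<G\ltimes N'$ is smooth and connected, and $\phi:H\to G$ is the projection. Every character of $H$ is the pull-back of a character of $G$. The group $P(F)$ has finitely many orbits on $X:=G(F)/\phi H(F)$.}
\medskip

Here $\phi H(F)$ means $\phi(H(F))$. Changing the base point of $X$ amounts to conjugating $H$, and we do so freely. Put $X_E=G(E)/\phi H(E)$. Then $X_\bK$ is the ultrapower of $X$, so $P(\bK)$ has finitely many orbits on it, and each of them meets $X$. For $x\in X_\bK$ define
$$\overline H_x:=\{\bar g\mid g\in G(\cO),\ gx=x\}<G(F).$$
This is the limit of the stabilizers along a sequence that represents $x$.

\begin{thm}\label{thm:limit}
Assume $(*)$. Let $x\in X_\bK$ be outside $Z(G)(\bK)G(\cO)X$. After translating $x$ by an element of $G(\cO)$, one can find a $(Q,\mu)$-degenerate subgroup $H'$ for the derived group $G^\der$, and a central extension
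$$1\to Y\to S\overset{\sigma}{\to}H'\to1$$
with $S$ smooth, such that $\sigma(S(F))\subset\overline H_x$. The action of $\mu$ lifts to $S$ and is trivial on $Y$. In characteristic 0, the group $Y$ is trivial.
\end{thm}

\subsection{Eigenfunctions}\label{ss:eigen}$ $

Write $P=MU$, and let $A<M$ be the maximal split torus. Call a point of $X$ \emph{generic} if its $P(F)$-orbit is open. Generic points are dense by (F1). An \emph{eigenfunction} is a non-zero regular function $f$ on some $G^{[d]}$ such that, for some $\chi_f\in X^*(P)$,
$$f(qg\phi(h))=\chi_f(q)f(g)\qquad\text{for } q\in P(F),\ g\in G(F),\ h\in H(F).$$
We view it as a function on $X$. By (F2), it does not vanish at generic points.

\begin{lem}\label{lem:eigen}
Let $x_0\in X$ be generic and $\chi\in X^*(P)$. Some positive multiple of $\chi$ is trivial on the stabilizer of $x_0$ in $P(F)$ if and only if some positive multiple of $\chi$ has the form $\chi_f-\chi_{f'}$.
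\end{lem}

\begin{proof}
The ``if'' part is clear. For the converse, take $x_0$ as the base point. By (F2) applied to the identity component of $\phi^{-1}(P)^\natural$, we may assume that $\chi\circ\phi$ is trivial on $\phi^{-1}(P)(F_s)$. Thus, for $F_s$-points $(q,h)$ of $P\times H$, the value $\chi(q)$ depends only on $q\phi(h)$.

Apply Lemma \ref{lem:section}(i) to the multiplication $P\times H\to G$, and pull $\chi$ back to $\Sigma$. The two further pull-backs to $\Sigma\times_{G^{[d]}}\Sigma$ agree on $F_s$-points, and hence agree. So the function descends to a non-zero rational function $\rho$ on $G^{[d]}$ which satisfies $\rho(qg\phi(h))=\chi(q)\rho(g)$.

The Picard group of a smooth connected affine group is torsion. Hence a multiple of the polar divisor of $\rho$ is the divisor of a regular function $f'$. This divisor is stable under $P^{[d]}\times H^{[d]}$, so $f'$ is semi-invariant by Rosenlicht's unit theorem. Replacing $f'$ by a power, we may assume that its characters come from $P$ and $H$. Multiplying it by a character of $G$, we make it $H$-invariant. Then $f'$ and $f=\rho^mf'$ are eigenfunctions for a suitable $m>0$.
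\end{proof}

Fix eigenfunctions $f_1,\dots,f_r$ whose characters $\chi_j$ span, over $\bQ$, those of all eigenfunctions. Put $f_0=f_1\cdots f_r$ and $\chi_0=\sum_{j\geq 1}\chi_j$, and fix $d$ such that all $f_j$ are regular on $G^{[d]}$. Let $A_0<A$ be the largest subtorus killed by all $\chi_j$. Let $Q=LN\supset P$ be the parabolic subgroup such that the simple roots of $L$ are those whose coroots lie in $A_0$. Choose a split torus $A'$ in the center of $L$ such that $A'\times A_0\to A$ is an isogeny.

Let $W_j$ be the span of the left translates of $f_j$. It is a finite dimensional representation of $G^{[d]}$. By (F2) it is spanned by $U^-(F)f_j$, so its highest weight is $-\chi_j$. The set of weights is invariant under the Weyl group. It follows that $-\chi_j$ is dominant, and that the negative root subgroups of $L$ fix $f_j$. So $f_j$ is a $Q(F)$-eigenvector, and $W_j$ is spanned by $N^-(F)f_j$. In particular, $W_0$ is $Q^-$-regular, and $W_0^*$ is $Q$-regular.

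Put $V_j=W_j^*$. Evaluation gives equivariant maps $X_E\to V_j(E)\setminus0$, denoted by $x\mapsto x^{(j)}$, with $f_j(x)=\langle f_j,x^{(j)}\rangle$.

\begin{defn}
A point $x\in X_E$ is \textbf{good} if $|f_j(x)|=\|x^{(j)}\|$ for $0\le j\le r$. For any $x\in X_E$, scale each $x^{(j)}$ to norm one and reduce it. We denote by $\hH_x<G(F)$ the common stabilizer of the resulting vectors.
\end{defn}

The group $Q(\cO)$ preserves the set of good points and the values $|f_j|$. The reduction of an integral element that fixes $x$ lies in $\hH_x$.

\begin{lem}\label{lem:normal}
Let $x_0\in X$ be generic. Then $Q(F)x_0=C\,N(F)A'(F)x_0$ for a compact set $C\subset L(F)$.
\end{lem}

\begin{proof}
Since $A'$ is central in $L$, the statement depends only on the orbit $Q(F)x_0$. Take $x_0$ as the base point. By Lemma \ref{lem:eigen}, the identity component of $\phi^{-1}(P)^\natural$ has the same image as $A_0$ in the maximal split torus quotient of $P$. Hence it contains a split torus that maps onto a $P(F)$-conjugate of $A_0$. Moving $x_0$, we may assume that this conjugate is $A_0$.

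Let $R=\phi^{-1}(Q)^\natural$. Since $A_0$ contains the coroots of $L$, the group $R$ has a cocharacter $\lambda$ whose image lies in $A_0$ and satisfies $P_L(\lambda)=P\cap L$. The $R(F)$-orbit of the base point in $(P\cap L)(F)\backslash L(F)$ is open. Using the open cell $P_R(\lambda)U_R(-\lambda)$ and (F1), we see that the image of $U_R(-\lambda)(F)$ in $U_L(-\lambda)(F)$ is open. It is stable under $\lambda$, so it is everything.

Thus the image of $R(F)$ in $L(F)$ contains $U_L(-\lambda)(F)$ and a cocompact subgroup of $A_0(F)$. The lemma follows from the Iwasawa decomposition of $L(F)$ and the compactness of $M(F)/A(F)$.
\end{proof}

\subsection{Polar decomposition}\label{ss:polar}

\begin{lem}\label{lem:unique}
Every good point of $X_\bK$ lies in the $Q(\bK)$-orbit of a generic point of $X$. If two good points $x,x'$ lie in the same $Q(\bK)$-orbit and $|f_j(x)|=|f_j(x')|$ for all $j$, then $x'\in Q(\cO)x$.
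\end{lem}

\begin{proof}
We first prove the second assertion for the orbit of a generic point $x_0$. By Lemma \ref{lem:normal}, after translating $x$ and $x'$ by elements of $L(\cO)$ we have $x=nbx_0$ and $x'=n'b'x_0$, with $n,n'\in N(\bK)$ and $b,b'\in A'(\bK)$. The $\chi_j$ span $X^*(A')_\bQ$, so $b'b^{-1}$ is integral. We may therefore assume that $b=b'$. Now Lemma \ref{lem:proper} applies.

For the first assertion it is enough to consider a point $y\in X$ with $f_0(y)\ne0$. A sequence of generic points converging to $y$ defines a good point $y^*$ in the $Q(\bK)$-orbit of some generic point $x_0$, and $|f_j(y^*)|=1=|f_j(x_0)|$. By the above, $y^*=qx_0$ with $q\in Q(\cO)$. Hence $y=\bar qx_0$.
\end{proof}

\begin{prop}\label{prop:polar}
Every $G(\cO)$-orbit in $X_\bK$ contains a good point $x=bx_1$, with $b\in A'(\bK)$ and $x_1\in X$, such that $Q(F)\hH_x$ is open in $G(F)$.
\end{prop}

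\begin{proof}
Step 1. The openness condition.

Let $x$ be any point of the orbit, and let $y_j\in V_j(F)$ be the reduced vectors in the definition of $\hH_x$. The regular functions $g\mapsto\langle f_j,gy_j\rangle$ on $G^{[d]}$ are non-zero. For $g$ in the non-empty open subset of $G(F)$ where none of them vanishes, $gx$ is good and $|f_j(gx)|=\|x^{(j)}\|$.

If $g_1,g_2$ are two such elements and $g_2x\in Q(\bK)g_1x$, then Lemma \ref{lem:unique} gives $g_2\in Q(F)g_1\hH_x$. So finitely many of these double cosets cover an open set. By Baire's theorem one of them, say $Q(F)g_1\hH_x$, is open. Replace $x$ by $g_1x$. Now $x$ is good and $Q(F)\hH_x$ is open. Both properties are preserved by $Q(\cO)$.

Step 2. The decomposition.

By Lemmas \ref{lem:normal} and \ref{lem:unique} we may assume that $x=gx_0$, where $x_0$ is generic and $g\in N(\bK)b$ with $b\in A'(\bK)$. We claim that
\begin{equation}\label{eq:nbn}
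g\in N(\cO)\,b\,N(\cO).
\end{equation}
Write the Cartan decomposition $g=k_1ak_2$, with $k_i\in G(\cO)$ and $a\in A(\bK)$. Choose a minimal parabolic $P'\supset A$ such that $aP'(F)a^{-1}\subset G(\cO)$. The Bruhat decomposition gives $\bar k_2\in P'(F)wP(F)$. Replacing $a$ by $w^{-1}aw$, we may assume that $\bar k_2\in P(F)$.

Note that for an integral vector $y$ in any representation of $G^{[d]}$, and any $a'\in A(\bK)$, the weight decomposition gives
\begin{equation}\label{eq:semi}
\|a'y\|\ge\|a'\bar y\|.
\end{equation}
Put $y=x_0^{(0)}$. Since $x$ is good, $\|gf_0\|\,\|gy\|=1$. By \eqref{eq:semi}, $\|ak_2y\|\ge\|a\bar k_2y\|\ge|\chi_0(a)|$. Hence $\|ak_2f_0\|\le|\chi_0(a)|^{-1}=\|af_0\|$. Write $k_2=n^-q_2$ with $n^-\in N^-(\cO)$ and $q_2\in Q(\cO)$. The last inequality says that the vector $(an^-a^{-1})f_0$ is good in the $Q^-$-regular representation $W_0$. By Lemma \ref{lem:proper}, $an^-a^{-1}$ is integral. Therefore $g=q_1aq_2$ with $q_1\in Q(\cO)$. Write $q_1=n_1l_1$ and $q_2=l_2n_2$ according to $Q=LN$. Then $l_1al_2=b$, so $g=n_1bn_2$. This proves \eqref{eq:nbn}.

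Put $x_1=\bar n_2x_0$. We have $f_j(bx_1)=f_j(x)$, and \eqref{eq:semi} gives $\|(bx_1)^{(j)}\|\le\|x^{(j)}\|$. So $bx_1$ is good, and it lies in $Q(\cO)x$ by Lemma \ref{lem:unique}.
\end{proof}

\subsection{Unipotent elements of the limit}\label{ss:unip}$ $

Fix $x=bx_1$ as in Proposition \ref{prop:polar}, and take $x_1$ as the base point. Let $A''<A'$ be the subtorus killed by all the characters $\chi$ of $A'$ with $|\chi(b)|=1$. Translating $x$ by $A'(\cO)$, we may assume that $b$ is a $p^d$-th power in $A''(\bK)$.

Let $\chi_j'$ be the projection of $\chi_j$ to the span of the roots. Let $\Xi\subset X^*(A)_\bQ$ be the finite set that consists of the roots, the $\chi'_j$, and the differences of weights of each $V_j$. A finite system of rational linear equations and inequalities that is solvable in an ordered $\bQ$-vector space is solvable in $\bQ$. So there is a cocharacter $\mu$ of $A''$ such that, for $\chi\in\Xi$, the number $\langle\chi,\mu\rangle$ is positive, zero or negative according as $|\chi(b)|<1$, $=1$ or $>1$. Put
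$$U_\pm=U_G(\pm\mu),\qquad L_\mu=Z_G(\mu),\qquad P_+=L_\mu U_+,\qquad N_\pm=N\cap U_\pm .$$
Since $\mu$ is central in $L$, the variety $Q$ is the product of $N_+$, $Q\cap L_\mu$ and $N_-$, in this order or in the reverse one.

Call $a\in A''(E)$ \emph{adapted} if $a=b$, or $a=\mu(s)$ with $0<|s|<1$. Such an element centralizes $L_\mu$. The groups $aU_+(\cO)a^{-1}$ and $a^{-1}U_-(\cO)a$ consist of infinitesimal elements. By the choice of $\Xi$, the point $ax_1$ is good, and $\chi_j(a)^{-1}ax_1^{(j)}$ reduces to the component $y_j$ of $x_1^{(j)}$ of $\mu$-weight $\langle\chi_j,\mu\rangle$. In particular, the group $\hH:=\hH_{ax_1}$ does not depend on $a$, and is normalized by $\mu$. Put $\hH_\pm=\hH\cap U_\pm(F)$. We note three properties.
\begin{enumerate}
\item[(a)] If $g\in G(\cO)$ and $\bar g\in U_\pm(F)$, then $gax_1$ is good and $|f_j(gax_1)|=|f_j(ax_1)|$. Indeed, $\langle f_j,\bar gy_j\rangle=\langle f_j,y_j\rangle$.
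\item[(b)] If $u_+zu_-\in\hH$, with $u_\pm\in U_\pm(F)$ and $z\in L_\mu(F)$, then all three factors lie in $\hH$. To see this, compare the $\mu$-weights in $zu_-y_j=u_+^{-1}y_j$.
\item[(c)] $\hH_\pm\cap N(F)=1$. Indeed, this group is compact by Lemma \ref{lem:proper}, and is normalized by $\mu$.
\end{enumerate}

The aim of this subsection is the following proposition.

\begin{prop}\label{prop:lift}
Let $(E,a)$ be $(\bK,b)$ or $(\bL,\mu(t))$. Then every element of $\hH_\pm$ is the reduction of an integral element of $a\,\phi H(E)\,a^{-1}$.
\end{prop}

For the proof we need three lemmas. Denote by $D$ the unipotent group $\phi^{-1}(U_+)$.

\begin{lem}\label{lem:dec}
Let $g\in G(\bK)$ be integral with $\bar g\in P_+(F)$, and let $u\in U_+(\bK)$ satisfy $ug\in\phi H(\bK)$. Then $u\in\phi D(\bK)\,U_+(\cO)$.
\end{lem}

\begin{proof}
The point $P_+ug$ of $P_+\backslash G$ reduces to the base point. By (F1), there is an infinitesimal $h_1\in\phi H(\bK)$ such that $h_2=ugh_1^{-1}$ lies in $P_+(\bK)$. The $L_\mu$-component of $h_2$ is integral. By (F1) again, the map $\phi H(F)\cap P_+(F)\to L_\mu(F)$ is open onto its closed image, so compact subsets of the image lift to compact sets. Hence $h_2\in\phi D(\bK)G(\cO)$, and the lemma follows.
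\end{proof}

\begin{lem}\label{lem:cocpt}
There is a compact set $C\subset U_+(F)$ such that $U_+(F)=N_+(F)\,C\,\phi D(F)$.
\end{lem}

\begin{proof}
It is enough to show that every $u\in U_+(\bK)$ lies in $N_+(\bK)U_+(\cO)\phi D(\bK)$. Since the number of $Q(F)$-orbits is finite, $ux_1\in Q(\bK)u'x_1$ for some $u'\in U_+(F)$. Choose an adapted $a=\mu(s)$ such that $aua^{-1}$ is infinitesimal. By (a) and Lemma \ref{lem:unique}, $aux_1=qau'x_1$ for some $q\in Q(\cO)$. Decompose $q=q_+q_0q_-$ with $q_\pm\in N_\pm(\cO)$ and $q_0\in L_\mu(\cO)$. Then
$$\big(u^{-1}\,a^{-1}q_+a\big)\cdot\big(q_0\,a^{-1}q_-a\,u'\big)\in\phi H(\bK).$$
The second factor is integral, with reduction in $P_+(F)$. By Lemma \ref{lem:dec}, the first factor lies in $\phi D(\bK)U_+(\cO)$, as required.
\end{proof}

The next lemma uses the normal form for additive polynomials from \cite{DK}.

\begin{lem}\label{lem:add}
Let $R$ be a smooth unipotent group and $\theta:R\to\Ga$ a homomorphism such that $\theta(R(F))$ is cocompact in $F$. Then for any $w\in\bL$ and $\eta>0$ there is $g\in R(\bL)$ with $\ord_t(w-\theta(g))>-\eta$.
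\end{lem}

\begin{proof}
In characteristic 0 the map $\theta$ is onto on points, so let $p>1$. By (F3) we may assume that $R$ is split. We divide $R$ by its derived group, and then by the subgroup of $p$-th powers. Both subgroups are split, so this does not change the image of $\theta$ over any field. Now $R$ is a vector group and $\theta=\sum\theta_i(x_i)$ with additive polynomials $\theta_i$. We discard those that are zero.

Let $\theta_{top}$ be the sum of the leading terms of the $\theta_i$. If it has a non-trivial zero over $F$, then an automorphism of $R$ lowers $\sum\deg\theta_i$. So we may assume that it has none. Substitutions of the form $x_i=\sum_j\varpi^jx_{ij}^{p^m}$ do not change the image over $\varpi$-fields, and allow us to make all the degrees equal. Thus $\theta_{top}=\sum c_ix_i^{p^e}$, where the $c_i$ are linearly independent over $F^{p^e}$.

Over $F$ we have $\theta-\theta_{top}=o(\theta_{top})$ at infinity. So cocompactness forces the $c_i$ to be a basis of $F$ over $F^{p^e}$. Then $\theta_{top}$ is bijective over $\bL$, and $\ord_t\theta_{top}(x)=p^e\min_i\ord_tx_i$. If $\ord_tw<0$ and $\theta_{top}(x)=w$, we get $\ord_t(w-\theta(x))\ge(\ord_tw)/p$. Iterating this proves the lemma.
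\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lift}]$ $

Step 1. Let $\cI$ be the group of all $\ep\in U_+(E)$ such that $a\ep a^{-1}$ is infinitesimal. We show that
\begin{equation}\label{eq:dense}
U_+(E)=N_+(E)\,\phi D(E)\,\cI .
\end{equation}
Choose a central series $U_+=U_0\supset U_1\supset\dots\supset1$ with quotients $\Ga$. Let $R_i$ be the group of pairs $(n,h)\in N_+\times D$ such that $n\phi(h)^{-1}\in U_i$. The map $\theta_i:R_i\to U_i/U_{i+1}$ given by $(n,h)\mapsto n\phi(h)^{-1}$ is a homomorphism.

We claim that $\theta_i(R_i(F))$ is cocompact. Write $w\in U_i(F)$ as $nc\phi(h)$ by Lemma \ref{lem:cocpt}. The image of $c$ in $(U_+/U_i)(F)$ lies in the $(N_+\times D)(F)$-orbit of $1$, which is closed by (F1). Hence $c=n_1c_1\phi(h_1)$, where $c_1\in U_i(F)$ and all three factors lie in fixed compact sets. Then $w\equiv c_1\cdot nn_1\phi(h_1h)$ modulo $U_{i+1}$. This proves the claim.

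It follows that $(U_i/U_{i+1})(E)$ is the sum of $\theta_i(R_i(E))$ and the image of $\cI\cap U_i(E)$. For $E=\bK$ this holds because $U_+(\cO)\subset\cI$. For $E=\bL$ we apply Lemma \ref{lem:add} to $R_i^\natural$. Here we use that a polynomial section $\Ga\to U_i$ maps $\{\ord_t>-\eta\}$ into $\cI$ when $\eta$ is small. Since $U_i/U_{i+1}$ is central, we get
$$N_+(E)\,\phi D(E)\,U_i(E)\,\cI=N_+(E)\,\phi D(E)\,U_{i+1}(E)\,\cI .$$
This gives \eqref{eq:dense} by induction.

Step 2. Proof for $u\in\hH_+$.

Apply \eqref{eq:dense} to $a^{-1}ua$. We obtain $u=ng\ep$, where $n\in N_+(E)$, $g\in a\phi H(E)a^{-1}$ and $\ep$ is infinitesimal. Then $n\cdot ax_1=u\ep^{-1}ax_1$. By (a) and Lemma \ref{lem:proper}, $n$ is integral. Hence $g$ is integral and $\bar g=\bar n^{-1}u$ lies in $\hH$. By (c), $\bar n=1$, so $\bar g=u$.

Step 3. Proof for $u\in\hH_-$.

The orbit $Q(F)x_1$ is open by Lemma \ref{lem:unique}. Apply Lemma \ref{lem:section}(i) to the multiplication $Q\times H\to G$, and let $(q_0,h_0)$ be the image of a point of $\Sigma(F)$. The element $a^{-1}ua$ is infinitesimal. By Hensel's lemma, $q_0(a^{-1}ua)\phi(h_0)$ lifts to a point of $\Sigma(\cO)$ that reduces to the chosen one. Hence $a^{-1}ua=q\phi(h)$ with $q\in Q(E)$ infinitesimal and $h\in H(E)$.

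Decomposing $q$, we get $u=n\ep g$, where $n\in N_-(E)$, $\ep$ is infinitesimal and $g=a\phi(h)a^{-1}$. Then $n\cdot\ep ax_1=uax_1$, and we conclude as in Step 2.
\end{proof}

\subsection{Proof of Theorem \ref{thm:limit}}\label{ss:smooth}$ $

We keep the notation of the previous subsection.

Step 1. Construction of smooth models.

Let $\kappa'$ be a central cocharacter of $G$ that contracts $N'$. For positive integers $m,m'$ put $\nu=m\mu+m'\kappa'$. Let $\cH_\nu$ be the schematic closure of $\nu(s)H\nu(s)^{-1}$ in $(G\ltimes N')\times\Spec F[s]$. It is a flat group scheme, smooth outside $s=0$, and $\Gm$ acts on it by $c\cdot(g,s)=(\nu(c)g\nu(c)^{-1},cs)$.

Let $\cH'_\nu$ be its group smoothening \cite[\S7.1, Theorem 5]{BLR}. This is a smooth affine group scheme with the same $F[[s]]$-points. It is obtained by successive dilatations in canonically defined smooth subgroups of the special fiber, and so it inherits the action of $\Gm$. Let $S_\nu$ be its fiber at $s=0$. We have a homomorphism $S_\nu\to G$, which is equivariant for the action of $\Gm$ on $G$ through $m\mu$. Its kernel is unipotent, because each dilatation has unipotent kernel on the special fiber \cite[Theorem 1.5]{WW}. Denote by $J_\nu$ and $J^\circ_\nu$ the images of $S_\nu(F)$ and $S^\circ_\nu(F)$. They are closed subgroups of $G(F)$, and $J_\nu^\circ$ has finite index in $J_\nu$.

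Step 2. $J^\circ_\nu\subset\overline H_x$ for all $\nu$.

By (F2), the group $J^\circ_\nu$ is generated by its elements of the form $j=u_+zu_-$, with $u_\pm\in U_\pm(F)$ and $z\in L_\mu(F)$. Specialize $s$ to an element of $\bK$ with $0<|s|<1$, and put $a=\mu(s^m)$. By Hensel's lemma for $\cH'_\nu$, the element $j$ is the reduction of $a\phi(h)a^{-1}$ for some $h\in H(\bK)$. So $j\in\hH$. By (b) and Proposition \ref{prop:lift} for $\bK$, we get $u_\pm\in\overline H_x$.

Furthermore, $\phi(h)\in U_+(\bK)g$ for an integral $g$ with $\bar g=z$. By Lemma \ref{lem:dec}, $\phi H(\bK)$ meets $U_+(\cO)g$. Since $\phi H(F)$ is closed, it contains an element $uz$ with $u\in U_+(F)$. Then $b(uz)b^{-1}$ fixes $x$ and reduces to $z$. Thus $j\in\overline H_x$.

Step 3. $J^\circ_\nu\supset\hH_\pm$ for some $\nu$.

Suppose that $h\in H(\bL)$ and $\mu(t)\phi(h)\mu(t)^{-1}$ is integral. Then $h$ defines a point of $\cH_\nu(F[[s]])$, where $s^m=t$, provided that $m$ is divisible enough and $m'$ is large enough. So by Proposition \ref{prop:lift} for $\bL$, the countably many closed groups $J_\nu\times J_\nu$ cover $\hH_+\times\hH_-$. By Baire's theorem, there is $\nu$ such that $J^\circ_\nu\cap\hH_\pm$ is open in $\hH_\pm$ for both signs. These intersections are stable under $m\mu$, so they equal $\hH_\pm$. We fix such a $\nu$.

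Step 4. The central extension.

Enlarge $d$ and apply Lemma \ref{lem:section}(ii) to $S^\circ_\nu\to G$. We obtain a smooth connected group with an action of $\Gm$, and an equivariant homomorphism from it to $G^{[d]}$ with smooth unipotent kernel. Divide by the largest split subgroup of this kernel, and call the result $\sigma:S'\to G^{[d]}$. We still have $\sigma(S'(F))=J^\circ_\nu$.

Let $Y'=\ker\sigma$. Its identity component is wound, so $\Gm$ acts on this component trivially by (F3). Since there are no non-trivial homomorphisms $\Gm\to Y'$, it acts trivially on all of $Y'$. In characteristic 0 we have $Y'=1$.

Let $S<S'$ be generated by the two subgroups contracted by $\Gm$ in the two directions. It is smooth, connected and normal, and $\Gm$ acts trivially on $S'/S$. The centralizer of $Y'$ in $S'\rtimes\Gm$ is normal and contains $\Gm$, so it contains $S$. Hence $S$ is a central extension of $H':=\sigma(S)$ by $Y:=Y'\cap S$. By Step 2, $\sigma(S(F))\subset\overline H_x$.

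Let $u\in\hH_\pm$, and write $u=\sigma(g)$ with $g\in S'(F)$. For $c\in F^\times$ the element $(c\cdot g)g^{-1}$ lies in $S(F)$. Its image tends to $u^{-1}$ as $c^{\pm1}\to0$. Since $\sigma(S(F))$ is closed, it contains $\hH_\pm$.

Step 5. The group $H'$ is degenerate.

It is generated by subgroups that are contracted by $\pm\mu$. So it lies in $(G^\der)^{[d]}$ and has no non-trivial characters. Let $\mu'$ be the component of $\mu$ in $G^\der$. We check Definition \ref{def:deg} for $Q\cap G^\der$ and $\mu'$.

Since $Q(F)\hH$ is open, the multiplication $Q(F)\times\hH\to G(F)$ is an open map. By (b), the set $N(F)L_\mu(F)\hH_+\hH_-$ is therefore a neighborhood of $1$. Intersecting it with $G^\der(F)$ gives (D1).

The group $\sigma(S(F))\subset\hH$ is Zariski dense in $H'$, so $H'$ fixes all the $y_j$. The vector $y_0$ gives (D2).

The $\mu'$-weight of $y_j$ is $\langle\chi'_j,\mu\rangle$. Suppose that it vanishes for all $j$. Then $|\chi'_j(b)|=1$ for all $j$, so there is $z\in Z(G)(\bK)$ with $|f_j(z^{-1}x)|=1$ for all $j$. The points $z^{-1}x$ and $x_1$ are good, so Lemma \ref{lem:unique} gives $x\in zQ(\cO)x_1$. This contradicts the assumption on $x$. Thus (D3) holds, and the theorem is proved. \qed

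\section{Vanishing of Cuspidal Periods}\label{sec:van}

In this section we show that degenerate subgroups do not distinguish cuspidal representations. Because of the central extension in Theorem \ref{thm:limit}, we must allow certain twists.

Let $H$ be a smooth group. Call a class $\beta\in\oH^2_{\text{\'et}}(H,\Gm)$ \emph{multiplicative} if its pull-back under the multiplication $H\times H\to H$ is the sum of its pull-backs under the two projections. Over a non-Archimedean local field, such a class defines a smooth character
$$\psi_\beta(h)=\exp\big(2\pi i\,\inv\beta(h)\big).$$
If a cocharacter $\mu$ normalizes $H$, we call $\beta$ \emph{$\mu$-invariant} if its pull-backs to $\Gm\times H$ under the action and the projection agree.

\begin{thm}\label{thm:van}
Let $G$ be semisimple and let $H<G^{[d]}$ be $(Q,\mu)$-degenerate. Let $\beta$ be a multiplicative $\mu$-invariant class on $H$, equal to zero if $F$ has characteristic 0. Then $\Hom_{H(F)}(\pi,\psi_\beta)=0$ for every cuspidal representation $\pi$ of $G(F)$.
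\end{thm}

\subsection{A lemma on wound groups}$ $

The following lemma will be used to choose the second place.

\begin{lem}\label{lem:wound}
Let $k$ be a global function field and $v_0$ a place of $k$. Let $W$ be a smooth unipotent group over $k$ with wound identity component, and $\beta$ a multiplicative class on $W$. Then there are a finite separable extension $k'/k$ in which $v_0$ splits completely, and a place $v\nmid v_0$ of $k'$, such that $\psi_\beta$ is trivial on $W(k'_v)$.
\end{lem}

\begin{proof}
Extend $W$ and $\beta$ to a smooth group scheme $\cW$ over an open part of the curve of $k$. We claim that for almost all places $w$, the group $\cW(O_w^{ur})$ has finite index in $W(k_w^{ur})$. Here $O_w^{ur}$ is the ring of integers of the maximal unramified extension $k_w^{ur}$.

The claim is clear for finite \'etale groups. It is stable under extensions, since a smooth surjection is onto on $O^{ur}_w$-points. So by (F3) we may assume that $W$ is commutative, connected and wound. By a theorem of Overkamp and Suzuki \cite[Theorem 1.2]{OS}, such a group has a N\'eron model, locally of finite type, over the curve. The identity component of this model is of finite type, so it agrees with $\cW$ at almost all places. Each local component group is finite by \cite[\S10.2, Theorem 1]{BLR}. This proves the claim.

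Fix such a place $w\neq v_0$. Choose a finite unramified extension $E/k_w$ over which a set of coset representatives is defined, and which kills the values of $\beta$ at these representatives. The Brauer group of the ring of integers $O_E$ is trivial, so $\beta$ vanishes on $\cW(O_E)$. By multiplicativity it vanishes on $W(E)$. By weak approximation and Krasner's lemma, $E$ is a completion of a separable extension of $k$ in which $v_0$ splits completely.
\end{proof}

\subsection{Proof of Theorem \ref{thm:van}}$ $

Suppose that the theorem fails. Since $G$ is semisimple, a cuspidal representation is a direct sum of irreducible ones, and each of them is a direct summand of $\Sc(G(F))$. The group $H(F)$ is unimodular, since $H$ has no characters. So the $\psi_\beta$-coinvariants of $\Sc(G(F))$ under right translations are computed by integration over $H(F)$. We conclude that there is a matrix coefficient $\xi\in\Sc(G(F))$ of a cuspidal representation such that
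\begin{equation}\label{eq:nonzero}
\int_{H(F)}\xi(h)\psi_\beta(h)^{-1}dh\ne0 .
\end{equation}

Step 1. Passing to a global field.

We first express the hypotheses by finitely many algebraic data. Let $y,y'$ be as in (D2) and (D3). Since $H$ has no characters, Chevalley's theorem gives a vector $y''$ in a representation of $G^{[d]}$ whose stabilizer is exactly $H$. By (D1) and Lemma \ref{lem:section}(i), there is an \'etale map $\Sigma\to G^{[d']}$ such that $\Sigma\to G$ factors through the multiplication $N\times Z_G(\mu)\times H\to G$. By (F2), we can choose a point of $\Sigma(F)$ whose image $g_0\in G(F)$ satisfies $\ell(g_0y)\ne0$.

Let $k_0\subset F$ be a dense global subfield which is a $\varpi$-field. The data listed so far, together with $G$, $Q$, $\mu$, $H$ and $\beta$, are defined over a finitely generated $k_0$-algebra $B\subset F$, and so are the identities between them. Since $F/k_0$ is separable, we can take $B$ smooth. The points of $(\Spec B)(F)$ that are algebraic over $k_0$ are then dense.

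The scheme of isomorphisms between two semisimple group schemes is smooth. So near the tautological point of $(\Spec B)(F)$, the groups of $F$-points of the specializations of $G$ can be identified with $G(F)$ in a continuous way. The integral \eqref{eq:nonzero}, taken with respect to a left invariant relative volume form, is then a locally constant function of the point. We specialize the data at a nearby algebraic point.

Thus we may assume that all the data are defined over a global $\varpi$-field $k$, that $F=k_{v_0}$ for a place $v_0$, and that \eqref{eq:nonzero} holds. Because of the $k$-point of $\Sigma$, the element $g_0$ is an interior point of $N(k_v)Z_G(\mu)(k_v)H(k_v)$ for \emph{every} finite place $v$.

Let $\psi_w$ be the character of $H(k_w)$ defined by $\beta$. It is trivial on integral points for almost all $w$. By the reciprocity law for the Brauer group, $\prod_w\psi_w$ is trivial on $H(k)$. Let $\Sc_w$ be the space of smooth functions on $G(k_w)$ that satisfy $f(gh)=\psi_w(h)f(g)$ and have compact support modulo $H(k_w)$. By \eqref{eq:nonzero}, integration of $\xi$ gives a function $f_{v_0}\in\Sc_{v_0}$ that generates a cuspidal representation and satisfies $f_{v_0}(1)\ne0$.

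Step 2. The second place.

Put $W=(H\cap g_0^{-1}N^{[d]}g_0)^\natural$. By Lemma \ref{lem:proper}, $W(F)$ is compact, so the identity component of $W$ is wound. After replacing $k$ by a finite extension inside $F$, we can choose a finite place $v\ne v_0$ such that $\psi_v$ is trivial on $W(k_v)$. This follows from Lemma \ref{lem:wound} in positive characteristic, and is automatic in characteristic 0.

By (D3), there is $z\in\mu(k_v^\times)$ such that $zy'=\tau y'$, where $\tau\in k_v^\times$ and $|\tau|_v<1$. Define an automorphism $T$ of the representation $\Sc_v$ by $(Tf)(g)=f(gz^{-1})$.

Step 3. There are $f_v\in\Sc_v$ with $f_v(1)\ne0$, and elements $\zeta_1,\dots,\zeta_m$ of the Bernstein center of $G(k_v)$, such that
\begin{equation}\label{eq:rec}
f_v=\zeta_1Tf_v+\dots+\zeta_mT^mf_v .
\end{equation}

In this step all groups stand for their $k_v$-points. Let $\Omega$ be the set of interior points $g$ of $NZ_G(\mu)H$ with $\ell(gy)\ne0$. It is open and contains $g_0$. It is stable under $Q$ on the left, and under $H$ and $z$ on the right. By Lemma \ref{lem:proper}, $N$ acts properly on $\Omega/H$. Hence for $f\in\Sc_v$ supported in $\Omega$ the integral
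$$(If)(g)=\int_Nf(ng)\,dn$$
has compactly supported integrand. If $If=0$, then $f$ is killed by averaging over a large compact subgroup of $N$. So the image $\cM$ of $I$ is the space of $N$-coinvariants of these functions, and it is an $L$-submodule of the Jacquet module $(\Sc_v)_N$.

The orbit $Ng_0H$ is closed in $\Omega$, and $\psi_v$ is trivial on $W$. So there is $f$ that is non-negative and non-zero on $Ng_0$. Therefore $\cM\ne0$.

The element $z$ normalizes $N$, $H$ and $\psi_v$, and is central in $Z_G(\mu)$. Hence $(If)(gz^{-1})=(If)(z^{-1}g)$ for $g\in\Omega$. Thus $T$ acts on $\cM$ as a non-zero scalar multiple of the central element $z\in L$.

Let $\cM'$ be a non-zero Bernstein component of $\cM$. By Bernstein's second adjointness theorem (see \cite{Bus}), the inclusion $\cM'\subset(\Sc_v)_N$ corresponds to a non-zero morphism from the (suitably normalized) parabolic induction of $\cM'$ along $Q^-$ to $\Sc_v$. This morphism commutes with $T$. The center of a Bernstein component of $L$ is finite over the Bernstein center of $G$, compatibly with parabolic induction \cite{BD}. So on the image of our morphism, $T^{-1}$ satisfies a monic polynomial over the Bernstein center of $G$. This gives \eqref{eq:rec} for every $f_v$ in the image. The image is a non-zero subrepresentation, so we can arrange that $f_v(1)\ne0$.

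Step 4. The theta series.

For the remaining places choose $f_w\in\Sc_w$ with $f_w(1)\ne0$. For almost all $w$, we take the function that equals $1$ on the integral points of $G^{[d]}$ and is supported on their product with $H(k_w)$. Let $\Phi_i$ be the product of $T^if_v$ and all the $f_w$ with $w\ne v$, and put
$$\Theta_i(g)=\sum_{\gamma\in G(k)/H(k)}\Phi_i(g^{-1}\gamma),\qquad g\in G(k)\backslash G(\bA).$$
There is a compact set $C\subset G(\bA)$ such that $\Phi_i$ is supported in $Cz^iH(\bA)$. The cosets $\gamma$ that contribute to the sum correspond injectively to rational vectors $\gamma y''$ in the compact set $gCz^iy''$. So the sum is locally finite. If $k$ is a number field, counting these vectors gives
\begin{equation}\label{eq:growth}
|\Theta_i(g)|\le c_1^{\,i+1}\|g\|^{c_2}\qquad(i\ge0),
\end{equation}
where $\|\cdot\|$ now denotes a height on $G(\bA)$, and $c_1,c_2$ are constants. The same count shows that $\Theta_0$ has uniform moderate growth.

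Shrink the support of $f_w$ at one finite place $w\ne v_0,v$, so that only $\gamma=1$ contributes to $\Theta_0(1)$. Then $\Theta_0\ne0$. Under $G(k_{v_0})$ it generates a cuspidal representation, so all its constant terms vanish. Cuspidal functions of uniform moderate growth are rapidly decreasing, and over function fields they have compact support \cite[\S I.2]{MW}. Hence $\Theta_0$ is a non-zero element of the cuspidal part of $L^2(G(k)\backslash G(\bA))$. So there is a cusp form $\varphi$, in an irreducible cuspidal automorphic representation, such that the numbers
$$a_i=\int_{G(k)\backslash G(\bA)}\Theta_i(g)\overline{\varphi(g)}\,dg$$
satisfy $a_0\ne0$.

Step 5. The contradiction.

Suppose that $\Theta_i(g)\ne0$. Then the set $\tau^igCy'$ contains a non-zero rational vector $\gamma y'$. By the product formula, $\|g\|\ge c_3|\tau|_v^{-c_4i}$ for positive constants $c_3,c_4$. If $k$ is a function field, it follows that $a_i=0$ for large $i$, since $\varphi$ has compact support. If $k$ is a number field, then \eqref{eq:growth} and the rapid decay of $\varphi$ show that $a_i=O(R^{-i})$ for every $R>1$.

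On the other hand, the $\zeta_j$ act by scalars on the representation generated by $\varphi$. So \eqref{eq:rec} gives a recursion $a_i=\alpha_1a_{i+1}+\dots+\alpha_ma_{i+m}$ with constant coefficients. Iterating it, we get
$$|a_0|\le c_5^{\,i}\max_{i\le j<i+m}|a_j|$$
for a constant $c_5$ and all $i$. Hence $a_0=0$, a contradiction. \qed

\section{Proofs of the Main Theorems}\label{sec:main}

In this section we combine Theorems \ref{thm:limit} and \ref{thm:van}.

\subsection{Cuspidal representations}

\begin{thm}\label{thm:supp}
Assume $(*)$. Let $V$ be a cuspidal representation of $G(F)$ and let $\xi\in V$. Then there is a compact set $\Omega\subset X$ such that for every $x\notin Z(G)(F)\Omega$,
$$\xi\in\operatorname{Span}\{h\xi'-\xi'\mid\xi'\in V,\ h\in G^1,\ hx=x\}.$$
\end{thm}

\begin{proof}
Suppose not. Exhausting $X$ by compact open sets, we get a sequence of points $x_i$ at which the inclusion fails, and which defines a point $x\in X_\bK$ outside $Z(G)(\bK)G(\cO)X$. We claim that the coinvariants of $V$ under $\overline H_x\cap G^\der(F)$ vanish.

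The claim is invariant under translation of $x$ by $G(\cO)$. So it is enough to show that $V_{\sigma(S(F))}=0$, where $\sigma:S\to H'$ is given by Theorem \ref{thm:limit}. In characteristic 0 this is Theorem \ref{thm:van}, applied to the restriction of $V$ to $G^\der(F)$.

In positive characteristic, consider the connecting homomorphism $H'(F)\to\oH^1(F,Y)$ in flat cohomology. Its kernel is $\sigma(S(F))$. It is continuous, and it is open because $S$ is smooth \cite{Ces}. We use Rosengarten's local duality theorem \cite[\S1.2]{Ros}. For any commutative algebraic group $Y$ over $F$, with dual sheaf $\widehat Y=\mathcal Hom(Y,\Gm)$, it states that $\oH^1(F,Y)$ has finite exponent and that the cup product identifies its Pontryagin dual with $\oH^1(F,\widehat Y)$.

Thus $V_{\sigma(S(F))}$ is a smooth representation of an open subgroup of $\oH^1(F,Y)$. This subgroup is abelian and is a union of compact open subgroups. So if the representation is non-zero, it has a one dimensional quotient. The character of this quotient extends to $\oH^1(F,Y)$, and so comes from a class $\eta\in\oH^1(F,\widehat Y)$. As a character of $H'(F)$ it equals $\psi_\beta$, where $\beta$ is the cup product of $\eta$ with the class of the $Y$-torsor $S\to H'$. The class $\beta$ is multiplicative because the extension is central. It is $\mu$-invariant because the action of $\mu$ lifts to $S$ and is trivial on $Y$. This contradicts Theorem \ref{thm:van}, and the claim is proved.

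So $\xi$ is a finite sum $\sum_j(h_j\xi_j-\xi_j)$ with $h_j\in\overline H_x\cap G^\der(F)$. Each $h_j$ is the limit, along the ultrafilter, of elements $h_{j,i}$ that fix $x_i$. For some $i$ we then have $h_{j,i}\in G^1$ and $h_{j,i}\xi_j=h_j\xi_j$ for all $j$. This contradicts the choice of $x_i$.
\end{proof}

The condition on characters in $(*)$ can always be arranged, as follows. Let $H<G\ltimes N'$ be smooth and connected, and let $T_H$ be its maximal split torus quotient. Embed $H$ diagonally in $(G\times T_H)\ltimes N'$, and denote by $\widetilde X$ the corresponding homogeneous space of $(G\times T_H)(F)$. If $P(F)$ has finitely many orbits on $X$, then $\widetilde X$ satisfies $(*)$.

\begin{proof}[Proof of Theorem \ref{C}]
The group $(H^\natural)^\circ(F)$ has finite index in $H(F)$. So we may assume that $H$ is smooth and connected. Apply Theorem \ref{thm:supp} to $\widetilde X$, with $N'=1$ and with $T_H(F)$ acting trivially on $V$. Then project the compact set to $G(F)/H(F)$.
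\end{proof}

\subsection{Finite generation}$ $

Call a representation $V$ of $G(F)$ \emph{locally finitely generated} if all its Bernstein components are finitely generated. This is equivalent to finite generation of $V^K$ over $\cH_K(G(F))$ for all $K$. The property passes to subquotients, extensions and Jacquet modules \cite{BD}. We use Bernstein's criterion \cite[\S2.1]{AAG}, which by second adjointness can be stated as follows. If every cuspidal component of every Jacquet module of $V$, including $V$ itself, is finitely generated, then $V$ is locally finitely generated.

\begin{lem}\label{lem:cuspfg}
Assume $(*)$. Then every cuspidal component of $\Sc(X)$ is finitely generated.
\end{lem}

\begin{proof}
Let $e$ be the projector to a cuspidal component. Choose $K$ such that all the representations in this component are generated by their $K$-invariant vectors. Then $e\Sc(X)$ is generated by the functions $e1_{Kx}$.

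Let $H_x$ be the stabilizer of $x\in X$. Integration over $H_x$ gives a map $I_x:\Sc(G(F))\to\Sc(X)$ that commutes with left translations and sends $1_K$ to a positive multiple of $1_{Kx}$. Under right translations by $H_x$ it transforms by the modular character of $H_x$. For the base point, this character is the ratio of the moduli of the adjoint actions of $H$ on the Lie algebras of $H$ and $(\ker\phi)^\natural$. By $(*)$ it is the absolute value of a character of $G$. So $I_x$ is invariant under $H_x\cap G^1$ for all $x$.

The space $e\Sc(G(F))$ is cuspidal under right translations. Applying Theorem \ref{thm:supp} to $\xi=e1_K$, we get $e1_{Kx}=0$ for $x\notin Z(G)(F)\Omega$. Since $\Omega$ meets finitely many $K$-orbits, the lemma follows.
\end{proof}

Let $H<G$ be any algebraic subgroup, and put $H_1=(H^\natural)^\circ$. Call a smooth character of $H(F)$ \emph{toric} if its restriction to $H_1(F)$ is the pull-back of a smooth character of $T_{H_1}(F)$. Such characters form a group, which contains the modular character.

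\begin{thm}\label{thm:fg}
The following are equivalent.
\begin{enumerate}
\item The pair $(G,H)$ is $F$-spherical.
\item The compact induction $\ind_{H(F)}^{G(F)}\chi$ is locally finitely generated for every toric character $\chi$.
\item $\Sc(G(F)/H(F))$ is locally finitely generated.
\end{enumerate}
\end{thm}

\begin{proof}
(1)$\Rightarrow$(2). The representation $\ind_{H(F)}^{G(F)}\chi$ is a quotient of $\ind_{H_1(F)}^{G(F)}\chi$. The latter is the space of coinvariants of $\Sc((G\times T_{H_1})(F)/H_1(F))$ with respect to a character of $T_{H_1}(F)$. So it is enough to treat the trivial character, for all $F$-spherical pairs.

Let $Q'=G'\ltimes N'$ be a parabolic subgroup of $G$. The Jacquet module of $\Sc(G(F)/H(F))$ along $N'$ has a finite filtration indexed by the $Q'(F)$-orbits. Each graded piece is a quotient of $\Sc(Q'(F)/R(F))_{N'(F)}$, where $R=((Q'\cap gHg^{-1})^\natural)^\circ$ for some $g\in G(F)$. Let $\phi:R\to G'$ be the projection. Integration along the $N'(F)$-orbits gives
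$$\Sc(Q'(F)/R(F))_{N'(F)}\cong\ind_{\phi R(F)}^{G'(F)}\delta .$$
Here $\delta^{\pm1}$ is the modulus of the action of $R(F)$ on $N'(F)/(N'\cap R)(F)$. It is the absolute value of a character of $R$, namely the ratio of the determinants on the Lie algebras of $N'$ and $(N'\cap R)^\natural$.

Hence this representation is the space of coinvariants of $\Sc(\widetilde X)$ with respect to a character of $T_R(F)$, where $\widetilde X$ is constructed from $R<Q'$. By (1), a minimal parabolic subgroup of $G'$ has finitely many orbits on $G'(F)/\phi R(F)$. So $\widetilde X$ satisfies $(*)$. By Lemma \ref{lem:cuspfg}, the cuspidal components of all the graded pieces are finitely generated. Bernstein's criterion now gives (2).

(2)$\Rightarrow$(3) is trivial.

(3)$\Rightarrow$(1). Put $X=G(F)/H(F)$ and $P^1=M^1U(F)$. By (3), the space of coinvariants $\Sc(X)_{P^1}$ is finitely generated over the Noetherian ring $\bC[M(F)/M^1]$. The group $P^1$ is a union of compact subgroups. So taking coinvariants is exact, and does not kill non-zero non-negative functions. Hence $X'\mapsto\Sc(X')_{P^1}$ is strictly monotone on open $P(F)$-stable subsets $X'\subset X$. It follows that closed $P(F)$-stable subsets satisfy the descending chain condition.

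Suppose that there are infinitely many orbits, and choose a minimal closed stable subset $X''$ that contains infinitely many. It is not a union of two proper closed stable subsets. So by Baire's theorem it has a dense orbit. This orbit is open in $X''$ by (F1), and its complement contradicts minimality.
\end{proof}

This proves Theorem \ref{B}. Finally, we obtain the following refinement of Theorem \ref{A}. The passage from multiplicities to $\Ext$ groups goes back to \cite{AS}.

\begin{thm}\label{thm:mult}
Let $(G,H)$ be an $F$-spherical pair and let $\chi$ be a toric character of $H(F)$. Then $\Ext^i_{H(F)}(\pi,\chi)$ is finite dimensional for all $i\ge0$ and all representations $\pi$ of $G(F)$ of finite length. Moreover, $\dim\Hom_{H(F)}(\pi,\chi)$ is bounded as $\pi$ ranges over the irreducible representations in a Bernstein component.
\end{thm}

\begin{proof}
The full induction of $\chi$ is the smooth dual of $V=\ind_{H(F)}^{G(F)}\chi'$, for a toric character $\chi'$. By Frobenius reciprocity and duality,
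$$\Ext^i_{H(F)}(\pi,\chi)\cong\Ext^i_{G(F)}(V,\widetilde\pi).$$
Only finitely many Bernstein components of $V$ contribute. By Theorem \ref{thm:fg} they are finitely generated, and so have resolutions by finitely generated projective representations. Since $\widetilde\pi$ is admissible, the $\Ext$ groups are finite dimensional.

If the relevant component of $V$ is generated by $m$ vectors fixed by $K$, then $\dim\Hom_{H(F)}(\pi,\chi)\le m\dim\pi^K$. The last assertion now follows from Bernstein's uniform admissibility theorem.
\end{proof}

\end{document}
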